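\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Stable solutions to fractional Allen-Cahn equations]{Improved Energy Estimates and Three-Dimensional Rigidity for Stable Solutions to Fractional Allen-Cahn Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

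\begin{abstract}
We consider bounded stable solutions of $(-\Delta)^su=f(u)$ in $\R^d$ for $1/2\le s<1$. Gui and Li bounded their fractional energy in $B_R$ by $CR^{d+2s-2}\log^2R$. In every dimension we improve this to $CR^{d-1+\frac{2s-1}{2s+1}}$ for $s>1/2$, and to $CR^{d-1}\log^{3/2}R$ for $s=1/2$.

Starting from this estimate, we prove that stable solutions of the fractional Allen-Cahn equation in $\R^3$ are $1$-D for every $1/2<s<1$. In particular they have the optimal energy growth $R^2$. The nonlocal De Giorgi conjecture in $\R^4$ follows for the same powers, with no assumption on the limits at infinity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Stable De Giorgi Conjecture for the Fractional Laplacian}
For $0<s<1$ write
\[
(-\Delta)^su(x)=\mathrm{P.V.}\int_{\R^d}\big(u(x)-u(y)\big)K(x-y)\,dy,\qquad K(\xi)=\frac{C(d,s)}{|\xi|^{d+2s}}.
\]
Let $d\ge2$ and $f\in C^{1,\alpha}([-1,1])$ with $\alpha>\max\{0,1-2s\}$. We study the equation
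\begin{equation}\label{AC}
(-\Delta)^su=f(u),\quad |u|\le1\quad\text{in }\R^d.
\end{equation}
The nonlocal part of the associated energy is, up to a constant factor,
\[
\mathcal J^s(u,\Omega)=\frac12\iint_{(\R^d\times\R^d)\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{d+2s}}\,dx\,dy.
\]
A solution is \emph{stable} if
\begin{equation}\label{stable}
\int f'(u)\varphi^2\,dx\le\frac12\iint K(x-y)\big(\varphi(x)-\varphi(y)\big)^2dx\,dy
\end{equation}
for all $\varphi\in C^2_c(\R^d)$, and hence for all Lipschitz $\varphi$ with compact support. It is \emph{$1$-D} if it depends only on $e\cdot x$ for some unit vector $e$.

We call $f$ an \emph{Allen-Cahn nonlinearity} if
\begin{equation}\label{H}
f^{-1}(0)=\{-1,0,1\},\qquad f'(\pm1)<0<f'(0),\qquad\int_{-1}^1f=0.
\end{equation}
The model is $f(u)=u-u^3$. Under \eqref{H}, the equation on $\R$ has exactly one solution $g$ with $g'>0$, $g(\pm\infty)=\pm1$ and $g(0)=0$, see \cite[Theorem 2.4]{CS2}. We call the functions $g(e\cdot x-a)$ \emph{layers}.

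\begin{conjecture}\label{conj}
If $d\le7$ and $f$ is an Allen-Cahn nonlinearity, then all stable solutions of \eqref{AC} are $1$-D.
\end{conjecture}

\subsection{Background and Motivation}
De Giorgi asked whether bounded solutions of $-\Delta u=u-u^3$ with $\partial_{x_d}u>0$ are $1$-D when $d\le8$. The answer is positive for $d=2$ by Ghoussoub and Gui \cite{GG} and for $d=3$ by Ambrosio and Cabr\'e \cite{AC}. Savin \cite{Sav09} treated $d\le8$ when the limits as $x_d\to\pm\infty$ are $\pm1$. In general these two limits are stable solutions in $\R^{d-1}$, which is why one wants to classify stable solutions.

For the Laplacian in $\R^3$, this classification was obtained in 2026 by Liu, Luo, Wang, Wei, Wei and Wu \cite{LLW} and by Chan, Fern\'andez-Real, Figalli, Florit-Simon and Serra \cite{CFFFS}. Both proofs follow a geometric scheme introduced for a free boundary problem in \cite{CFFS}. Both control the exponentially small interaction between transition layers through the second order estimates of Wang and Wei \cite{WW}. The preprint \cite{OAI} announces the classification for the Laplacian up to dimension seven.

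For the fractional Laplacian, layers interact through tails that decay only like a power. Monotone solutions are known to be $1$-D for $d\le3$ and all $s$, see \cite{CSM,CS2,SV,CC10,CC14,DFV}. For $1/2<s<1$, Savin \cite{Sav18} proved that minimizers are $1$-D when $d\le7$.

\subsection{Previous Results on Conjecture \ref{conj}}
The case $d=2$ is contained in \cite{CSM,CS2,SV}. Figalli and Serra \cite{FS} settled the case $d=3$, $s=1/2$, building on the BV estimate of Cinti, Serra and Valdinoci \cite{CSV}. Gui and Li \cite[Proposition 1.7]{GL} extended the energy estimates of \cite{FS} to all powers. For $1/2\le s<1$ and $R\ge2$ they proved that stable solutions satisfy
\begin{equation}\label{GL}
\int_{B_R}|\nabla u|\le CR^{d+2s-2}\log R,\qquad \mathcal J^s(u,B_R)\le CR^{d+2s-2}\log^2R.
\end{equation}

For $s<1/2$ they obtained the sharp bounds $CR^{d-1}$ and $CR^{d-2s}$. These were found independently by Cabr\'e, Cinti and Serra \cite{CCS}, who also reduced Conjecture \ref{conj} in that range to the flatness of stable nonlocal minimal cones. For $f(u)=u-u^3$, this gives the conjecture for $s$ slightly below $1/2$ and $d\le7$, see \cite{CCS,CDSV,DSTV}, and for $s$ close to $0$ and $d=3$, see \cite{Ts}.

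For $1/2<s<1$ we know of no improvement of \eqref{GL}, and to our knowledge Conjecture \ref{conj} was open in every dimension $d\ge3$.

\subsection{Contribution of this Paper}
Throughout, we set
\[
\beta=\frac{2s-1}{2s+1}.
\]
Our first result lowers the exponent $d-1+(2s-1)$ in \eqref{GL} to $d-1+\beta$. As $s\to1$ the former tends to the trivial exponent $d$, whereas $\beta<1/3$. Condition \eqref{H} is not needed here.

\begin{theorem}\label{thmA}
Let $1/2\le s<1$, and let $u$ be a stable solution of \eqref{AC}. Let $L_0\ge2$ be an upper bound for $\|\nabla u\|_{L^\infty(\R^d)}$. There is $C=C(d,s)$ such that, for every ball of radius $R\ge1$,
\begin{equation}\label{BV}
\int_{B_R}|\nabla u|\le
\begin{cases}
CR^{d-1}\log^{1/2}(L_0R),& s=1/2,\\
CR^{d-1}(L_0R)^\beta,&1/2<s<1,
\end{cases}
\end{equation}
and
\begin{equation}\label{energy}
\mathcal J^s(u,B_R)\le
\begin{cases}
CR^{d-1}\log^{3/2}(L_0R),& s=1/2,\\
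CL_0^{2s-1}R^{d-1}(L_0R)^\beta,&1/2<s<1.
\end{cases}
\end{equation}
\end{theorem}

Our main result is Conjecture \ref{conj} in dimension three for all $s>1/2$.

\begin{theorem}\label{thmB}
Let $d=3$ and $1/2<s<1$, and let $f$ satisfy \eqref{H}. Then every stable solution of \eqref{AC} is either $\pm1$ or a layer. In particular, for $R\ge1$,
\[
\int_{B_R}|\nabla u|\le2\pi R^2,\qquad\mathcal J^s(u,B_R)\le C(s,f)R^2.
\]
\end{theorem}

\begin{corollary}\label{corC}
Let $1/2<s<1$, and let $u:\R^4\to(-1,1)$ solve $(-\Delta)^su=u-u^3$ with $\partial_{x_4}u>0$. Then $u$ is $1$-D.
\end{corollary}

Both theorems start from a nonlocal form of the Sternberg-Zumbrun inequality \cite{SZ}; for inequalities of this kind see \cite{SV,CF}. We split the kernel into indicator functions of balls, and use that $|\int_{B_t}\nabla u|$ never exceeds its value for a single flat jump from $-1$ to $1$. Related arguments give the separation of graphical sheets of stable nonlocal minimal surfaces in \cite{CDSV,DSTV}.

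For Theorem \ref{thmB} we borrow the global scheme of \cite{CFFS,CFFFS,LLW}. One isolates a finite cluster of points at which $u$ is far from a layer. One then bounds the intrinsic area growth of the interface around it, as Pogorelov \cite{Pog} did for stable minimal surfaces, and finishes with a logarithmic cutoff. The new work lies in passing from \eqref{stable} to an inequality on the interface. It uses no analogue of \cite{WW} and has two parts.
\begin{itemize}
\item Lemma \ref{surface} constructs, by a nonlinear mollification of $u$, a surface whose curvature is controlled with an almost sharp constant.
\item Proposition \ref{key} allows the test function to take unrelated values on neighboring sheets. The resulting errors are absorbed by a favorable term that the neighboring sheets themselves produce. The absorption needs $2\beta<2s-1$, so it depends on Theorem \ref{thmA}.
\end{itemize}

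\begin{remark}
Heuristically, parallel layers at distance $\rho$ are stable in $B_R$ when $\rho^{-1-2s}\lesssim R^{-2}$, which leaves room for $R^\beta$ of them. We do not claim that Theorem \ref{thmA} is optimal for entire solutions, and we do not settle Conjecture \ref{conj} for $4\le d\le7$.
\end{remark}

\subsection{Outline of this paper}
Section 2 contains the proof of Theorem \ref{thmA}. Section 3 describes the transition set in $\R^3$. In Section 4 we prove the stability inequality for intrinsic cutoffs, and in Section 5 we deduce Theorem \ref{thmB}. Corollary \ref{corC} is proved in the appendix.

\section{Stability Scale by Scale and Proof of Theorem \ref{thmA}}

Let $u$ be a stable solution, with $s\ge1/2$. By \cite[Lemma 4.4]{CS1} and \cite[Propositions 2.8 and 2.9]{Sil}, $u$ is bounded in $C^{2,\alpha'}(\R^d)$ for some $\alpha'>0$, in terms of $d,s,f$ only. Moreover $(-\Delta)^s\partial_iu=f'(u)\partial_iu$ pointwise. Put
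\[
d\mu=|\nabla u|\,dx,\qquad\nu=\frac{\nabla u}{|\nabla u|},\qquad\Theta(x,y)=1-\nu(x)\cdot\nu(y)=\tfrac12|\nu(x)-\nu(y)|^2,
\]
with $\nu=e_1$ where $\nabla u=0$. We abbreviate $d\mu(x)d\mu(y)$ to $d\mu^2$, and write
\[
K(\xi)=\int_{|\xi|}^\infty\kappa(t)\,dt,\qquad\kappa(t)=(d+2s)C(d,s)\,t^{-d-1-2s}.
\]
For $t>0$ define
\[
\cA_t(x)=\int_{B_t(x)}\Theta(x,y)\,d\mu(y),\qquad S_t(x)=\nu(x)\cdot\int_{B_t(x)}\nabla u=\mu(B_t(x))-\cA_t(x).
\]
The function $\cA_t$ is nonnegative and nondecreasing in $t$. By the divergence theorem,
\begin{equation}\label{flux}
S_t(x)\le c_dt^{d-1}-\int_{\partial B_t(x)}\frac{|\nu(x)\cdot(y-x)|}{t}\big(1-|u(y)|\big)\,d\mathcal H^{d-1}(y)\le c_dt^{d-1},
\end{equation}
where $c_d=\int_{\partial B_1}|y_1|$. In particular $c_3=2\pi$.

\begin{lemma}\label{basic}
Let $t_*>0$. For $0<t\le t_*$ let $P_t$ be a symmetric subset of $\{(x,y):|x-y|<t\}$, depending measurably on $t$ and equal to the whole set for small $t$. Put
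\[
P_t(x)=\{y:(x,y)\in P_t\},\qquad b_t(x)=S_t(x)-\mu(P_t(x)).
\]
Then every Lipschitz function $\eta\ge0$ with compact support satisfies
\[
-\int_0^{t_*}\kappa(t)\int\eta^2b_t\,d\mu\,dt\le\frac12\int_0^{t_*}\kappa(t)\iint_{P_t}\big(\eta(x)-\eta(y)\big)^2d\mu^2\,dt+Ct_*^{-1-2s}\int\eta^2d\mu,
\]
with $C=C(d,s)$. Moreover $b_t(x)=-\cA_t(x)$ whenever $P_t(x)=B_t(x)$.
\end{lemma}

\begin{proof}
Test the equation for $\partial_iu$ with $\eta^2\partial_iu$ and sum over $i$. Subtracting the result from \eqref{stable} with $\varphi=\eta|\nabla u|$ gives
\[
0\le\frac12\iint K(x-y)\Big[\big(\eta(x)-\eta(y)\big)^2-\big(\eta(x)^2+\eta(y)^2\big)\Theta(x,y)\Big]d\mu^2.
\]
Both terms are integrable, because $2|\nabla u(x)||\nabla u(y)|\Theta(x,y)\le|\nabla u(x)-\nabla u(y)|^2$. Hence
\[
0\le\int_0^\infty\kappa(t)\Big[\frac12\iint_{|x-y|<t}\big(\eta(x)-\eta(y)\big)^2d\mu^2-\int\eta^2\cA_t\,d\mu\Big]dt.
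\]
Set $P_t=\emptyset$ for $t>t_*$. Outside $P_t$ we use $(\eta(x)-\eta(y))^2\le\eta(x)^2+\eta(y)^2$. By symmetry, the last bracket is then at most
\[
\frac12\iint_{P_t}\big(\eta(x)-\eta(y)\big)^2d\mu^2+\int\eta^2b_t\,d\mu.
\]
For $t>t_*$ we have $b_t\le c_dt^{d-1}$ by \eqref{flux}, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Replacing $u$ by $u(\cdot/L_0)$ and $R$ by $L_0R$, we may assume that $|\nabla u|\le1$ and $R\ge2$. This changes $f$, but no constant below depends on $f$. Let $\lambda=\log R$ if $s=1/2$, and $\lambda=1$ otherwise. For a small $\varepsilon=\varepsilon(d,s)$ put
\[
V=\sup_{x_0}\mu(B_R(x_0)),\qquad X=\sup_{x_0}\int_0^{\varepsilon R}\kappa(t)\int_{B_R(x_0)}\cA_t\,d\mu\,dt.
\]
Take $\eta$ equal to $1$ on $B_R(x_0)$ and to $0$ outside $B_{2R}(x_0)$, with $|\nabla\eta|\le1/R$. For $t_*\le R$, Lemma \ref{basic} with $P_t=\{|x-y|<t\}$ gives
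\begin{equation}\label{cutoff}
\int_0^{t_*}\kappa(t)\int_{B_R}\cA_t\,d\mu\,dt\le\int_0^{t_*}\frac{t^2\kappa(t)}{R^2}\int_{B_{3R}}\mu(B_t(x))\,d\mu(x)\,dt+Ct_*^{-1-2s}\mu(B_{2R}),
\end{equation}
where the large balls are centered at $x_0$. Since $\mu(B_t)\le Ct^d$, this shows that $X<\infty$. By \eqref{flux},
\begin{equation}\label{mass}
\mu(B_t(x))\le C\min\{t^d,t^{d-1}\}+\cA_t(x).
\end{equation}
Insert this in \eqref{cutoff} with $t_*=\varepsilon R$, and cover $B_{3R}$ by boundedly many balls of radius $R$. We get
\[
X\le C\lambda R^{-2}V+C\varepsilon^2X+C(\varepsilon R)^{-1-2s}V.
\]
Fix $\varepsilon$ so that $C\varepsilon^2\le1/2$. Then $X\le C\lambda R^{-2}V$.

Let $r\le\varepsilon R/2$. Since $\cA_t$ is nondecreasing, $\cA_r\le Cr^{d+2s}\int_r^{2r}\kappa(t)\cA_t\,dt$. Partition $B_R(x_0)$ into at most $C(R/r)^d$ sets of diameter less than $r$. The Cauchy-Schwarz inequality and \eqref{mass} give
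\[
\mu(B_R(x_0))^2\le C\Big(\frac Rr\Big)^d\int_{B_R(x_0)}\mu(B_r(x))\,d\mu(x)\le C\Big(\frac Rr\Big)^d\big(r^{d-1}V+r^{d+2s}X\big).
\]
Therefore $V\le CR^d(r^{-1}+\lambda r^{2s}R^{-2})$. The choice $r=c(R^2/\lambda)^{1/(1+2s)}$ is admissible for small $c=c(d,s)$. It yields
\[
V\le CR^{d-1+\beta}\lambda^{1/(1+2s)},
\]
which is \eqref{BV}.

For $|\xi|\le R$ we have $\int_{B_R}|u(x+\xi)-u(x)|^2dx\le\min\{2,|\xi|\}\,|\xi|\,\mu(B_{2R})$. Integrating against $|\xi|^{-d-2s}$, and using $|u|\le1$ for $|\xi|>R$, we obtain
\begin{equation}\label{interp}
\mathcal J^s(u,B_R)\le C\lambda\,\mu(B_{2R})+CR^{d-2s}.
\end{equation}
Scaling back gives \eqref{energy}.
\end{proof}

\section{The Transition Set in Dimension Three}

From now on $d=3$, $1/2<s<1$, $f$ satisfies \eqref{H}, and $u$ is a stable solution. Constants are \emph{universal} if they depend only on $s$ and $f$. The letters $C$ and $c$ denote such constants. We write $x=(x',x_3)$, and $B'_r$ denotes a disc in $\R^2$. Set
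\[
\gamma=2s-1-2\beta=\frac{(2s-1)^2}{2s+1}>0.
\]
Theorem \ref{thmA} gives $\mu(B_t)\le C\min\{t^3,t^{2+\beta}\}$. Inserting this in \eqref{cutoff} with $t_*=R=r$, we find for concentric balls and $r\ge1$ that
\begin{equation}\label{curv}
\int_0^r\kappa(t)\int_{B_r}\cA_t\,d\mu\,dt\le Cr^{-2}\mu(B_{3r})\le Cr^\beta.
\end{equation}

Fix $\tau\in(0,1)$ and $c_0>0$ such that $f'(a)\le-c_0$ for $\tau\le|a|\le1$. The \emph{transition set} $\cT$ is the closed $r_0$-neighborhood of $\{|u|\le\tau\}$. Here $r_0\in(0,1/2)$ is universal and so small that $|u|\le(1+\tau)/2$ on $\cT$. Put
\[
z(x)=1+\dist(x,\cT).
\]

\begin{lemma}\label{decay}
If $\cT=\emptyset$, then $u\equiv\pm1$. Otherwise $1-|u|\le Cz^{-2s}$ and $|\nabla u|\le Cz^{-1-2s}$.
\end{lemma}

\begin{proof}
Suppose that $(-\Delta)^sw+q(y)w=\phi$ in $B_r(x)$, with $q\ge c_0$. Then
\begin{equation}\label{barrier}
|w(x)|\le c_0^{-1}\|\phi\|_{L^\infty(B_r(x))}+Cr^{-2s}\|w\|_{L^\infty(\R^3)}.
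\end{equation}
This follows from the maximum principle with the barrier $c_0^{-1}\|\phi\|_\infty+\|w\|_\infty(\Upsilon((\cdot-x)/r)+Cr^{-2s})$, where $\Upsilon\ge0$ is smooth, $\Upsilon(0)=0$, and $\Upsilon=1$ outside $B_1$.

Let $r\ge1$ and $B_r(x)\cap\cT=\emptyset$, and say $u>\tau$ in this ball. Applying \eqref{barrier} to $w=1-u$, with $\phi=0$, proves the first two assertions.

Next take $w=\varphi\,\partial_iu$, where $\varphi$ is a cutoff equal to $1$ on $B_{r/4}(x)$ and supported in $B_{r/2}(x)$. For $y\in B_{r/8}(x)$, an integration by parts gives
\[
\big((-\Delta)^sw-f'(u)w\big)(y)=\int K(y-\xi)(1-\varphi(\xi))\,\partial_iu(\xi)\,d\xi=O(r^{-1-2s}).
\]
Thus $|\nabla u(x)|\le Cr^{-1-2s}+Cr^{-2s}\sup_{B_{r/2}(x)}|\nabla u|$. We use this twice and note that $4s>1+2s$.
\end{proof}

Given a large number $k$, we call $p\in\cT$ \emph{good} if
\[
\iint_{B_k(p)\times B_k(p)}\Theta\,d\mu^2\le\frac1k,
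\]
and \emph{bad} otherwise. At a bad point,
\begin{equation}\label{badmass}
\int_{B_k(p)}\cA_t\,d\mu\ge\frac1k\qquad\text{for all }t\ge2k.
\end{equation}
We write $o(1)$ for quantities that tend to zero as $k\to\infty$, uniformly in $u$ and in the good point, with the previously chosen parameters fixed.

\begin{lemma}\label{compact}
\emph{(i)} For every $p\in\cT$ we have $\mu(B_C(p))\ge c$.

\emph{(ii)} Fix $M$. If $k$ is large and $p$ is good, there are Euclidean coordinates with origin in $B_C(p)$ in which $\|u-g(x_3)\|_{C^1(B_M)}=o(1)$.

\emph{(iii)} If some point is good for arbitrarily large $k$, then $u$ is a layer.
\end{lemma}

\begin{proof}
Stable solutions form a compact family in $C^2_{\rm loc}$. Testing \eqref{stable} with wide cutoffs shows that the only stable constants are $\pm1$. Since $|u(p)|\le(1+\tau)/2$, (i) follows by contradiction.

Suppose that $\iint\Theta\,d\mu^2=0$ and $|u(0)|<1$. Then $\nu$ is constant $\mu$-a.e., so $u=h(e\cdot x)$ with $h'\ge0$. The limits of $h$ at $\pm\infty$ are stable constants, hence equal to $\pm1$. The strong maximum principle gives $h'>0$, so $h$ is a translate of $g$. This proves (iii), and (ii) follows by compactness.
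\end{proof}

The constant that plays the role of surface tension is
\[
\sigma=\frac12\int_\R\int_{\R^3}K(\xi)\,\xi_1^2\,g'(a)g'(a-\xi_3)\,d\xi\,da.
\]
Integrating by parts in $\xi_1$ gives $(1+2s)\int_{\R^2}K\xi_1^2\,d\xi'=\int_{\R^2}K|\xi|^2d\xi'=C|\xi_3|^{1-2s}$. Since $g'\in L^1\cap L^\infty$, it follows that $0<\sigma<\infty$ and
\begin{equation}\label{sigma}
\frac12\int_\R\int_{\R^3}K(\xi)\,|\xi|^2g'(a)g'(a-\xi_3)\,d\xi\,da=(1+2s)\sigma<3\sigma.
\end{equation}

We now construct the surface that replaces the zero set of $u$. Its second fundamental form is denoted by $A$.

\begin{lemma}\label{surface}
There are a universal $\ell\ge2$ and a closed set $Z\subset\R^3$, independent of $k$, with the following properties for large $k$.

\emph{(i)} Fix $M$. About a good point, the coordinates in Lemma \ref{compact}(ii) can be chosen so that $Z$ coincides in $B_M$ with a smooth graph $x_3=h(x')$, where $\|h\|_{C^2}=o(1)$.

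\emph{(ii)} Let $\Sigma$ be a relatively open subset of $Z$ consisting of good points. Let $\phi\ge0$ on $\Sigma$ and $\phi^*\ge0$ on $\R^3$ be Borel functions with $\phi(p)\le\phi^*(x)$ whenever $|x-p|<10\ell$. Then
\begin{equation}\label{Abound}
\frac{99}{100}\,\sigma\int_\Sigma|A|^2\phi\le\int_0^\ell\kappa(t)\int\phi^*\cA_t\,d\mu\,dt.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: an identity for the layer.} Let $K_\ell(\xi)=\int_{1/\ell}^\ell\kappa(t)1_{\{|\xi|<t\}}dt$. Choose $\chi\in C_c((-1,1))$ with $0\le\chi\le1$, and then $\ell$, so that $w=\chi(g)g'$ is supported in $(-\ell,\ell)$ and
\[
\sigma_0:=\frac12\int_\R\int_{\R^3}K_\ell(\xi)\,\xi_1^2\,w(a)w(a-\xi_3)\,d\xi\,da>\frac{99}{100}\,\sigma.
\]
Take a radial function $0\le W\in C_c^\infty(B'_{3\ell})$ that is constant on $B'_{2\ell}$ and has integral $1$. For $i=1,2$ put
\[
\overline W(x,y)=\int_0^1W\big((1-r)x'+ry'\big)\,dr,\qquad J_i(x,y)=K_\ell(x-y)(x_i-y_i)\overline W(x,y).
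\]
Note that $J_i(y,x)=-J_i(x,y)$. Let $K^1\ge0$ be the radial function supported in $\overline B_\ell$ with $\nabla K^1(\xi)=-K_\ell(\xi)\xi$. Define
\[
\Phi(x',a)=\int_{\R^3}K^1(\xi)\,w(a-\xi_3)\int_0^1r\,W(x'-r\xi')\,dr\,d\xi\ge0.
\]
Integration by parts in $\xi_i$ gives
\begin{equation}\label{fluxid}
\int J_i(x,y)\,w(y_3)\,dy=-\partial_i\Phi(x),\qquad\int\Phi(x)\,w(x_3)\,dx=\sigma_0.
\end{equation}
As a function of $x'$, $\Phi$ is smooth and radial. It is constant for $|x'|\le\ell$ and vanishes for $|x'|\ge4\ell$. Hence $\Phi(x',a)=\widetilde\Phi(|x'|^2,a)$, where $\widetilde\Phi(\cdot,a)$ is smooth on $\R$ and constant on $(-\infty,\ell^2]$.

\emph{Step 2: the surface.} Define
\[
\Psi(x,\lambda)=\int_0^\lambda\chi(\lambda_1)\,\widetilde\Phi\big(|x|^2-g^{-1}(\lambda_1)^2,\,g^{-1}(\lambda_1)\big)\,d\lambda_1,
\]
and let $Z$ be the zero set of
\[
v(p)=\int\Psi(x-p,u(x))\,dx-\int\Psi(x,g(x_3))\,dx.
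\]
The function $\Psi$ is smooth and radial in $x$, and it vanishes for $|x|\ge5\ell$. So $v$ is smooth, and the construction commutes with rigid motions. Also
\begin{equation}\label{gradv}
\nabla v(p)=\int\widetilde\Phi\big(|x-p|^2-g^{-1}(u)^2,\,g^{-1}(u)\big)\,\chi(u)\,\nu\,d\mu(x).
\end{equation}
If $u=g(x_3)$, then $v$ is a nondecreasing function of $p_3$ alone, which vanishes at $0$ and has derivative $\sigma_0$ there. About a good point, $v$ differs from this function by $o(1)$ in $C^2$ on fixed balls. This proves (i).

\emph{Step 3: the curvature.} Let $p\in\Sigma$. Choose coordinates in which $p=0$ and $\nabla v(0)$ is a positive multiple of $e_3$. Then $|\nabla v(0)|=\sigma_0+o(1)$, and $u-g(x_3)=o(1)$ in $C^1(B_{10\ell})$. Let $\Omega=B'_{5\ell}\times(-\ell,\ell)$, and let $\bar\mu$ be the restriction of $\chi(u)\mu$ to $\Omega$. Its density is $w(x_3)+o(1)$. Put
\[
Y=\iint_{\Omega\times\Omega}K_\ell(x-y)\,\Theta\,d\mu^2.
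\]

By \eqref{gradv}, the components $\nu_1,\nu_2$ have zero mean with respect to a bounded nonnegative weight on $\Omega$ of mass $\sigma_0+o(1)$. Hence, for $j=1,2$,
\[
\int_\Omega\nu_j^2\,dx\le C\iint_{\Omega\times\Omega}|\nu(x)-\nu(y)|^2dx\,dy\le CY.
\]
For the last inequality, divide the segment $[x,y]$ into $\lceil12\ell\rceil$ equal parts, and use that $K_\ell\ge c$ on $B_1$ and $|\nabla u|\ge c$ on $\Omega$.

Now differentiate \eqref{gradv} and use \eqref{fluxid}. For $i,j\in\{1,2\}$ we obtain
\[
\partial_{ij}v(0)=\int\big(-\partial_i\Phi+o(1)\big)\nu_j\,d\bar\mu=\frac12\iint J_i(x,y)\big(\nu_j(x)-\nu_j(y)\big)\,d\bar\mu^2+o(1)Y^{1/2}.
\]
In $L^2(K_\ell\overline W\,d\bar\mu^2)$, the functions $x_1-y_1$ and $x_2-y_2$ have Gram matrix $2\sigma_0I+o(1)$. By Bessel's inequality,
\[
\sum_{i,j\le2}|\partial_{ij}v(0)|^2\le\frac{\sigma_0}2\iint K_\ell\overline W\,|\nu(x)-\nu(y)|^2d\bar\mu^2+o(1)Y.
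\]
The left side equals $|\nabla v(0)|^2|A(p)|^2$. Indicating the dependence on $p$ by a subscript, we conclude that
\[
\sigma_0|A(p)|^2\le\iint_{\Omega_p\times\Omega_p}\big(\overline W_p(x,y)+o(1)\big)K_\ell(x-y)\,\Theta\,d\mu^2.
\]

Fix $x$ and $y$. By (i), the points $p\in\Sigma$ with $x,y\in\Omega_p$ lie on a bounded piece of a graph with slope $o(1)$. Since $\int W=1$, the integral of $\overline W_p(x,y)+o(1)$ over these points is at most $1+o(1)$. Multiplying by $\phi(p)$ and integrating over $\Sigma$ gives \eqref{Abound}.
\end{proof}

\begin{lemma}\label{density}
For $p\in\cT$ and $r\ge1$ we have $cr^2\le|\cT\cap B_r(p)|\le Cr^{2+\beta}$. The upper bound holds for every center $p\in\R^3$.
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{compact}(i) and Theorem \ref{thmA}. For the lower bound we may assume that $r$ is large, since $\cT\cap B_1(p)$ contains a ball of radius $r_0$. In this proof $k$ is a fixed large universal number.

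We claim that $\mu(B_{3r}(p))\ge cr^2$. If $B_{r/2}(p)$ contains a bad point, this follows from \eqref{badmass} and \eqref{curv}. Otherwise $\Sigma=Z\cap\cT\cap B_{r/2}(p)$ is a properly embedded surface in $B_{r/2}(p)$ that meets $B_C(p)$. Its area is at most $C\mu(B_r(p))$. By \eqref{Abound} and \eqref{curv}, $\int_\Sigma|A|^2\le Cr^{-2}\mu(B_{3r}(p))$. Simon's monotonicity inequality \cite[Section 1]{Sim} states that a smooth surface through $q$, properly embedded in $B_\rho(q)$, satisfies
\[
c\le\rho^{-2}\Area(\Sigma\cap B_\rho(q))+\int_{\Sigma\cap B_\rho(q)}|A|^2.
\]
Taking $\rho=r/4$ proves the claim.

By Kato's inequality, $(-\Delta)^s|\partial_iu|+c_0|\partial_iu|\le C1_{\cT}$ in distributions. Test this with a cutoff between $B_{3r}(p)$ and $B_{6r}(p)$, whose fractional Laplacian has $L^1$ norm at most $Cr^{3-2s}$. We get
\[
cr^2\le\mu(B_{3r}(p))\le C|\cT\cap B_{6r}(p)|+Cr^{3-2s}.
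\]
Since $3-2s<2$, the lemma follows.
\end{proof}

\section{A Stability Inequality for Intrinsic Cutoffs}

In this section and the next we assume, for contradiction, that $u$ is neither $\pm1$ nor a layer. We use parameters
\[
10\ell\le L\ll k\ll T\ll R\le\Lambda/10,
\]
where each of $L,k,T,R$ is sufficiently large in terms of $s$, $f$ and the preceding ones. A constant with subscript $k$ or $T$ may depend on the parameters up to that one. No constant depends on $R$, on $\Lambda$, or on the number $n$ defined below.

\subsection{An isolated cluster and the distance from it}
Fix $p_0\in\cT$. By Lemma \ref{compact}(iii), it is bad for large $k$. Let $\mathcal B\ni p_0$ be a maximal $2k$-separated set of bad points. By \eqref{badmass} and \eqref{curv},
\[
\#(\mathcal B\cap B_r(p_0))\le C_kr^\beta\qquad\text{for }r\ge1.
\]
Let $\mathcal C$ consist of the points of $\mathcal B$ that can be reached from $p_0$, within $\mathcal B$, by steps of length at most $\Lambda$. If $\mathcal C$ were unbounded, it would have at least $r/\Lambda$ points in every $B_r(p_0)$. Since $\beta<1$, it is finite. Put
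\[
n=\#\mathcal C\ge1,\qquad N_r=\{x:\dist(x,\mathcal C)\le r\}.
\]
There are no bad points in $N_{\Lambda/2}\setminus N_{2k}$. Therefore
\[
\Sigma=Z\cap\cT\cap\{2k<\dist(\cdot,\mathcal C)<\Lambda/2\}
\]
is a smooth surface to which \eqref{Abound} applies. Lemmas \ref{compact} and \ref{surface} also give the following local picture.

\begin{itemize}
\item[(F)] Let $p\in\cT\cap N_{\Lambda/3}\setminus N_{3k}$. In $B_{10^5L}(p)$, the function $u$ is $o(1)$-close in $C^1$ to a layer. In that ball $\Sigma$ is a single graph, $o(1)$-close in $C^2$ to the zero plane of this layer, and $\cT$ lies within a universal distance of the graph.
\end{itemize}

Let $\Gamma=\{z\le15L\}$ and $\Gamma_0=\{z\le10L\}$. A \emph{chain} is a finite sequence in $\Gamma$ with steps of length at most $100L$. Its length is the sum of the lengths of its steps. For $x\in\Gamma$, let $D(x)$ be the infimum of the lengths of chains from $x$ to $\Gamma\cap N_T$, truncated at $\Lambda$. Then $D=0$ on $\Gamma\cap N_T$, and $\{D\le r\}\subset N_{T+r}$ for $r<\Lambda$. Moreover
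\begin{equation}\label{DLip}
|D(x)-D(y)|\le|x-y|\qquad\text{if }x,y\in\Gamma\text{ and }|x-y|\le100L.
\end{equation}
In particular $D$ is $1$-Lipschitz along curves in $\Sigma$.

Let $\psi:[0,\infty)\to[0,1]$ be Lipschitz and nonincreasing, with $\psi(0)=1$ and $\psi(R)=0$. Put $\zeta=\psi\circ D$ on $\Gamma$. For $p\in\cT$ and $t\ge L$ let
\[
\omega(p,t)=\osc_{|r-D(p)|\le10^6t}\psi(r)+L\Lip\big(\psi;\{|r-D(p)|\le100L\}\big).
\]
Finally, fix a universal $\vartheta$ with $2/(1+2s)<\vartheta<1$, and set $t_*=R^\vartheta$.

\begin{proposition}\label{key}
Let $\cE(\psi)=\cE_1+C(\cE_2+\cE_3+T^{-\gamma}n)$, where
\begin{align*}
\cE_1&=\frac12\iint_{\{x,y\in\Gamma_0,\ |x-y|<L\}}K(x-y)\big(\zeta(x)-\zeta(y)\big)^2d\mu^2,\\
\cE_2&=\int_L^{60t_*}t^{\beta-2-2s}\int_{\cT}\omega(p,t)^2\,dp\,dt,\\
\cE_3&=t_*^{-1-2s}\,\big|\cT\cap\{D\le R+100L\}\big|.
\end{align*}
If the universal constant $C$ is large enough, then for some $c_k>0$,
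\begin{equation}\label{keyineq}
\frac{99}{100}\int_0^\ell\kappa(t)\int_{\Gamma_0}\zeta^2\cA_t\,d\mu\,dt\le\cE(\psi)\qquad\text{and}\qquad c_kn\le\cE(\psi).
\end{equation}
\end{proposition}

The point is that $\cE(\psi)$ does not involve the differences of $\zeta$ between distinct sheets of $\Sigma$.

\subsection{The choice of pairs}
For $x\in\R^3$ let $\cT_x=\cT\cap\overline B_{3z(x)}(x)$. We will apply Lemma \ref{basic} with the following sets. For $t\le L$, $P_t$ contains all pairs with $|x-y|<t$. For $L<t\le t_*$, it contains those pairs with $|x-y|<t$ that satisfy at least one of the conditions
\begin{align}
&\min\{z(x),z(y)\}\ge9t,\label{P1}\\
&\max\{z(x),z(y)\}\le11t\quad\text{and}\quad\osc_{\cT_x\cup\cT_y}D\le600t.\label{P2}
\end{align}
Write $b_t=b_t^+-b_t^-$. Then $b_t^+\le2\pi t^2$, and $b_t^+(x)=0$ if $t\le L$ or $z(x)\ge10t$. The favorable part of $b_t$ defines the locally finite measure
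\[
d\cM=\Big(\int_0^{t_*}\kappa(t)\,b_t^-\,dt\Big)d\mu\ \ge\ \Big(\int_0^\ell\kappa(t)\,\cA_t\,dt\Big)d\mu.
\]
The unfavorable part is measured, for $p\in\cT$ and $L<t\le t_*$, by
\[
Q(p,t)=t^{-2}\int_{\{x:\,p\in\cT_x\}}\frac{b_t^+(x)}{(1+|x-p|)^{3+2s}}\,dx\le C.
\]

We call $(p,t)$ \emph{simple} if $|D(q)-D(p)|\le300t$ for all $q\in\cT\cap B_{100t}(p)$. In that case $Q(p,t)=0$. Indeed, if $p\in\cT_x$, $z(x)<10t$ and $|x-y|<t$, then $\cT_x\cup\cT_y\subset B_{100t}(p)$, so \eqref{P2} holds.

The next lemma bounds $Q$ by $\cM$ in the remaining case. Put
\[
U(p,t)=\{x\in\Gamma_0\cap B_{10^6t}(p):|D(x)-D(p)|\le10^6t\}.
\]

\begin{lemma}\label{absorb}
Let $p\in\cT$, $D(p)\le R$ and $L<t\le t_*/1000$. Assume that $(p,t)$ is not simple and that $B_{10^6t}(p)\cap N_{3k}=\emptyset$. Then
\[
t^{-2s}+Q(p,t)\le Ct^\beta\,\cM(U(p,t)).
\]
\end{lemma}

\begin{proof}
Let $m=\cM(U(p,t))$. The left side is bounded, so we may assume that $m\le t^{-\beta}$. We will then bound it by $Cm$. Note that $B_{10^6t}(p)\subset N_{2R}$, so (F) applies throughout this ball.

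\emph{Step 1: the sheet near $p$ is a graph.} Place the origin at a point of $\Sigma\cap B_C(p)$, with tangent plane $\{x_3=0\}$. Suppose that, starting from the origin, $\Sigma$ continues as a graph $x_3=h(x')$ over $B'_r$, with $r\le10^5t$ and $|\nabla h|\le1/100$. The $L$-neighborhood of this graph lies in $U(p,t)$. So \eqref{Abound} gives
\begin{equation}\label{hess}
\int_{B'_r}|\nabla^2h|^2\le Cm.
\end{equation}
By (F) we also have $|\nabla^2h|\le1$. Morrey's inequality with exponent $q=2+\beta/2$ now yields
\[
\sup_{B'_r}|\nabla h|\le Cr^{1-2/q}m^{1/q}\le Ct^{-\beta/(2q)}\le\frac1{200},
\]
since $t>L$. By continuation in $r$, the surface $\Sigma$ contains such a graph $G$ over $B'_{10^5t}$, and \eqref{hess} holds on this disc. Let $G_0=G\cap\{|x'|\le5\cdot10^4t\}$.

Call a point of $\cT$ \emph{foreign} if its distance from $G$ is at least $L$. If $y_1,y_2\in\cT$ are not foreign, then \eqref{DLip} gives
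\begin{equation}\label{own}
|D(y_1)-D(y_2)|\le2|y_1-y_2|+6L.
\end{equation}
Since $(p,t)$ is not simple, $B_{100t}(p)$ contains a foreign point. For $q\in G_0$, let $\rho(q)$ be the distance from $q$ to the closed set of foreign points. By (F), $\rho\ge100L$.

\emph{Step 2: the mass carried by the sheet.} Let $L\le H\le r\le t_*$ with $r>L$, and let $\dist(x,G)\le H/100$. Suppose that $G\cap B_{4r}(x)$ is contained in $G_0$ and that $\rho\ge H$ on it. We claim that
\begin{equation}\label{deficit}
\mu(P_r(x))\ge2\pi r^2-C\Big(r^2\big(m+H^{-2s}\big)+1+\dist(x,G)^2\Big).
\end{equation}

If $y\in B_r(x)$ and $\dist(y,G)\le H/100$, then $z(y)\le1+H/100$. So $\cT_y$ lies in $B_{2r}(x)$ and contains no foreign point. The same holds for $\cT_x$. By \eqref{own} and \eqref{P2}, every such $y$ belongs to $P_r(x)$.

By \eqref{hess} and the Sobolev inequality, $h$ differs on $B'_{3r}(x')$ by at most $Cr\sqrt m$ from an affine function of slope at most $1/100$. Let $e$ be a unit normal to the graph of that function. Consider a line parallel to $e$ that cuts $B_r(x)$ in a chord of half-length $w$. It crosses $G$ at a point $q\in B_{2r}(x)$ with
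\[
|(q-x)\cdot e|\le a:=C\big(r\sqrt m+\dist(x,G)\big).
\]
If $w>a$, the open segment with endpoints $q\pm\delta e$, where $\delta=\min\{H/100,\,w-a\}$, therefore lies in $P_r(x)$.

The points of $\cT\cap B_H(q)$ are not foreign, so by (F) they are within a universal distance of $G$. Hence $z(q\pm\delta_1e)\ge\delta_1/2-C$ for $0\le\delta_1\le\delta$. By (F), $u$ changes sign across $G$. It cannot change sign again on the segment once the segment has left $\cT$. Lemma \ref{decay} then shows that the integral of $|\nabla u|$ along the segment is at least $2-C\delta^{-2s}$; for bounded $\delta$ this is trivial.

The lines have measure $2\pi w\,dw$. We discard those with $w\le2a+1$, and obtain
\[
2\pi r^2-\mu(P_r(x))\le C(1+a)^2+C\int_0^r\big(H^{-2s}+w^{-2s}\big)\,w\,dw.
\]
Since $H\le r$, this proves \eqref{deficit}.

\emph{Step 3: a foreign point contributes to $\cM$.} Let $\rho_1=\rho(q_1)$ be the minimum of $\rho$ on $G\cap\{|x'|\le200t\}$. Then $\rho_1\le101t$. We claim that
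\begin{equation}\label{gain}
m\ge c\rho_1^{-2s}.
\end{equation}

Let $q_0$ minimize $\rho(q)+|q'-q_1'|/100$ on $G_0$, and put $\rho_0=\rho(q_0)$. Then $\rho_0\le\rho_1$, $|q_0'|\le10300t$, and
\begin{equation}\label{pick}
\rho(q)\ge\rho_0-|q'-q_0'|/100\qquad\text{on }G_0.
\end{equation}
We may assume that $m\le\rho_0^{-2s}$, since otherwise \eqref{gain} holds.

Let $q^*$ be a foreign point with $|q^*-q_0|=\rho_0$. Apply \eqref{pick} at the point of $G$ that lies vertically above or below $q^*$. Together with the slope bound, this gives $|(q^*-q_0)\cdot e_3|\ge0.98\rho_0$.

Let $x\in B_{\rho_0/10}(q_0)$ with $\dist(x,G)\le1$. By (F), $\nu(x)$ is within $1/50$ of $e_3$ or $-e_3$. So every $y\in B_{\rho_0/10}(q^*)$ satisfies
\[
|\nu(x)\cdot(y-x)|\ge\tfrac12|y-x|,\qquad\tfrac12\rho_0<|y-x|<2\rho_0.
\]
By \eqref{pick}, we may use \eqref{deficit} with $H=\rho_0/2$ and $\rho_0/2\le r\le2\rho_0$. Combining it with \eqref{flux} and Lemma \ref{density}, we find
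\[
\int_{\rho_0/2}^{2\rho_0}b_r(x)\,dr\le C\rho_0^{3-2s}-\frac12\int_{B_{\rho_0/10}(q^*)}(1-|u|)\le C\rho_0^{3-2s}-c\rho_0^2\le-\frac c2\rho_0^2.
\]
The last step uses $s>1/2$ and $\rho_0\ge100L$. Thus $d\cM/d\mu\ge c\rho_0^{-2-2s}$ at $x$. These points $x$ form a subset of $U(p,t)$ of $\mu$-measure at least $c\rho_0^2$. Hence $m\ge c\rho_0^{-2s}$, which proves \eqref{gain}.

\emph{Step 4: conclusion.} Let $H=\min\{\rho_1,t\}\ge L$. By \eqref{gain}, $t^{-2s}\le H^{-2s}\le Cm$. For $|x-p|\le H/200$, we apply \eqref{flux} and \eqref{deficit} with $r=t$ to get
\[
b_t^+(x)\le Ct^2m+C(1+|x-p|)^2.
\]
For the other points we use $b_t^+\le2\pi t^2$. Therefore
\[
Q(p,t)\le Cm+Ct^{-2}H^{2-2s}+CH^{-2s}\le Cm.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{key}}
\emph{Step 1: the test function.} Let $\theta:[0,\infty)\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. We extend $\zeta$ by averaging over $\cT$:
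\[
\bar\zeta(x)=\frac{\int_{\cT}\theta(|x-p|/z(x))\,\zeta(p)\,dp}{\int_{\cT}\theta(|x-p|/z(x))\,dp},\qquad
\eta=\theta\Big(\frac z{5L}\Big)\zeta+\Big(1-\theta\Big(\frac z{5L}\Big)\Big)\theta\Big(\frac z{10t_*}\Big)\bar\zeta.
\]
By Lemma \ref{density}, the denominator and $|\cT_x|$ both lie between $cz(x)^2$ and $Cz(x)^{2+\beta}$. The function $\eta$ is Lipschitz, takes values in $[0,1]$, and has compact support. It equals $\zeta$ on $\Gamma_0$ and $1$ on $N_k$.

If $x\in N_k$ and $2k\le t\le4k$, then \eqref{P2} holds for all $y\in B_t(x)$, because $\cT_x\cup\cT_y\subset N_T$. So $b_t(x)=-\cA_t(x)$, and \eqref{badmass} gives $\int\eta^2d\cM\ge c_kn$. Both inequalities in \eqref{keyineq} will therefore follow from
\begin{equation}\label{goal}
\frac{99}{100}\int\eta^2d\cM\le\cE(\psi).
\end{equation}

By Lemma \ref{basic}, $\int\eta^2d\cM\le I_1+I_2+I_3$, where
\begin{gather*}
I_1=\frac12\int_0^{t_*}\kappa(t)\iint_{P_t}\big(\eta(x)-\eta(y)\big)^2d\mu^2\,dt,\\
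I_2=\int_L^{t_*}\kappa(t)\int\eta^2b_t^+\,d\mu\,dt,\qquad I_3=Ct_*^{-1-2s}\int\eta^2d\mu.
\end{gather*}
Define $\bar Q(p,t)=1$ for $t>t_*/1000$. For $L<t\le t_*/1000$, let $\bar Q(p,t)=0$ if $(p,t)$ is simple, and $\bar Q(p,t)=t^{-2s}+Q(p,t)$ otherwise. Put
\[
I_4=\int_L^{60t_*}t^{-2-2s}\int_{\cT}\zeta(p)^2\,\bar Q(p,t)\,dp\,dt.
\]
We will move integrals from $\R^3$ to $\cT$ by Fubini's theorem and the following consequence of Lemma \ref{decay}:
\begin{equation}\label{transfer}
z(x)^{-2}|\nabla u(x)|\le C(1+|x-p|)^{-3-2s}\qquad\text{for }p\in\cT_x.
\end{equation}

\emph{Step 2: $I_2$ and $I_3$.} If $x\in\Gamma$, then $|D(x)-D(p)|\le3z(x)\le45L$ for all $p\in\cT_x$. Hence, for every $x\in\R^3$ and $t\ge L$,
\[
\eta(x)^2\le\frac C{z(x)^2}\int_{\cT_x}\big(\zeta(p)^2+\omega(p,t)^2\big)\,dp,\qquad
\eta(x)^2\le\frac C{z(x)^2}\big|\cT_x\cap\{D\le R+100L\}\big|.
\]
With \eqref{transfer} this gives $I_2\le C(I_4+\cE_2)$ and $I_3\le C\cE_3$.

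\emph{Step 3: $I_1$.} Every pair that occurs in $I_1$ is of at least one of three kinds.

(a) \emph{$t\le L$ and $x,y\in\Gamma_0$.} These pairs contribute at most $\cE_1$.

(b) \emph{$t>L$ and \eqref{P2} holds.} For each $p\in\cT_x$, both $\eta(x)$ and $\eta(y)$ are averages of values of $\psi$ taken within $10^6t$ of $D(p)$. Thus
\[
\big(\eta(x)-\eta(y)\big)^2\le Cz(x)^{-2}\int_{\cT_x}\omega(p,t)^2\,dp.
\]
Since $\mu(B_t(x))\le Ct^{2+\beta}$, \eqref{transfer} shows that these pairs contribute at most $C\cE_2$.

(c) \emph{$\min\{z(x),z(y)\}\ge9\max\{L,|x-y|\}$.} On the segment $[x,y]$, the function $z$ is comparable to $z(x)$ and is at least $8\max\{L,|x-y|\}$. We integrate $\nabla\eta$ along the segment, and use Lemma \ref{decay} and $\int_{B_z}K(\xi)|\xi|^2d\xi\le Cz^{2-2s}$. This bounds the contribution by
\begin{equation}\label{deep}
C\int_{\{8L\le z\le30t_*\}}z^{-6s}|\nabla\eta|^2\,dx.
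\end{equation}
We claim that for almost every $x$ in this region, and all $t\in[z,2z]$ with $z=z(x)$,
\begin{equation}\label{gradeta}
|\nabla\eta(x)|^2\le Cz^{2\beta-4}\int_{\cT_x}\Big(\omega(p,t)^2+t^{2s}\zeta(p)^2\,\bar Q(p,t)\Big)dp.
\end{equation}
Differentiating the average gives
\[
|\nabla\bar\zeta(x)|^2\le Cz^{-6}\Big(\int_{\cT_x}|\zeta-\bar\zeta(x)|\Big)^2\le Cz^{\beta-4}\int_{\cT_x}|\zeta-\bar\zeta(x)|^2.
\]
If $\osc_{\cT_x}D\le1200z$, then $|\zeta(p)-\bar\zeta(x)|\le\omega(p,t)$ on $\cT_x$. Otherwise no $(p,t)$ with $p\in\cT_x$ is simple, so $t^{2s}\bar Q\ge1$ on $\cT_x$, and we use $\int_{\cT_x}|\zeta-\bar\zeta(x)|^2\le Cz^\beta\int_{\cT_x}\zeta^2$. In both cases $|\nabla\bar\zeta|^2$ obeys the bound \eqref{gradeta}.

The other terms in $\nabla\eta$ occur in two regions. Where $z\le15L$, they are bounded by $|\nabla\zeta|+C|\zeta-\bar\zeta|/L\le C\omega(p,t)/z$, for every $p\in\cT_x$. Where $z\ge20t_*$, they are bounded by $C\bar\zeta/z$, and there $\bar Q=1$. This proves \eqref{gradeta}.

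Average \eqref{gradeta} over $t\in[z,2z]$ and insert it in \eqref{deep}. For fixed $(p,t)$, the points $x$ involved lie in $\overline B_{3t}(p)$. Since $\beta<s$, we see that \eqref{deep} is at most
\[
C\int_L^{60t_*}t^{2\beta-2-6s}\int_{\cT}\big(\omega^2+t^{2s}\zeta^2\bar Q\big)\,dp\,dt\le C(\cE_2+I_4).
\]
Altogether,
\begin{equation}\label{almost}
\int\eta^2d\cM\le\cE_1+C(\cE_2+\cE_3+I_4).
\end{equation}

\emph{Step 4: absorption of $I_4$.} The range $t>t_*/1000$ contributes at most $C\cE_3$. In the remaining range we need only consider pairs $(p,t)$ that are not simple and have $D(p)\le R$.

Suppose first that $B_{10^6t}(p)$ meets $N_{3k}$. Since $(p,t)$ is not simple, $B_{100t}(p)\not\subset N_T$. Hence $t\ge10^{-7}T\ge k$ and $p\in N_{Ct}$. By Lemma \ref{density}, $|\cT\cap N_{Ct}|\le Cnt^{2+\beta}$. So these pairs contribute at most
\[
Cn\int_{10^{-7}T}^\infty t^{\beta-2s}\,dt\le CT^{-\gamma}n.
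\]

For the other pairs, Lemma \ref{absorb} gives $\bar Q\le C\min\{1,t^\beta\cM(U(p,t))\}$. Also $\zeta(p)\le\inf_{U(p,t)}\eta+\omega(p,t)$. Therefore
\[
\zeta(p)^2\,\bar Q(p,t)\le C\omega(p,t)^2+Ct^\beta\int_{B_{10^6t}(p)}\eta^2d\cM.
\]
By Fubini's theorem and Lemma \ref{density}, these pairs contribute at most
\[
C\cE_2+C\int_L^\infty t^{2\beta-2s}\,dt\int\eta^2d\cM\le C\cE_2+CL^{-\gamma}\int\eta^2d\cM.
\]
All the constants here are universal, and $\int\eta^2d\cM$ is finite. For large $L$, the last term is absorbed in \eqref{almost}. This proves \eqref{goal}.\qed

\section{Intrinsic Area Growth and Proof of Theorem \ref{thmB}}

Let $V(r)=\Area(\Sigma\cap\{D\le r\})$. The area of $\Sigma$ in any unit ball is bounded. Together with (F) and \eqref{DLip}, this gives, for $0\le r\le\Lambda/4$,
\begin{equation}\label{volumes}
\begin{gathered}
V(r)\le C_Tn(1+r)^3,\qquad|\cT\cap\{D\le r\}|\le CV(r+L)+C_Tn,\\
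|\Gamma_0\cap\{D\le r\}|\le C_T\big(V(r+11L)+n\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{area}
There is $r_T$ such that, for $r_T\le r\le\Lambda/20$,
\[
V(r)\le C_Tnr^2+\tfrac45\,V(1.04\,r).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: comparison with an intrinsic distance.} Let $E$ be a maximal $1$-separated subset of $\{q\in\Sigma\setminus N_{T/2}:D(q)\le16L\}$. Then $\#E\le C_Tn$. Let $d_E$ be the intrinsic distance from $E$ in $\Sigma$. By (F), $d_E\le2$ on the set from which $E$ was chosen. We claim that
\begin{equation}\label{dist}
D\le d_E+16L\ \text{ on }\Sigma,\qquad d_E\le1.01D+C_T\ \text{ on }\{D\le r\}\cap\Sigma\setminus N_T.
\end{equation}

The first inequality follows from \eqref{DLip}. For the second, take a chain from $p$ to $\Gamma\cap N_T$ of length at most $D(p)+1$, stopped at its first point in $N_T$. Cut it into pieces of length between $10^4L$ and $2\cdot10^4L$, the last one possibly shorter. Move each endpoint other than $p$ by at most $16L$ to a point of $\Sigma$. By (F), consecutive points are joined in $\Sigma$ by curves of length at most $1+o(1)$ times their Euclidean distance. Except for the last piece, this is at most $1.01$ times the length of the piece. The final point has $d_E\le2$, and \eqref{dist} follows.

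\emph{Step 2: Pogorelov's inequality.} Let $\varrho=1.02r$, and let $p\in\Sigma\setminus N_T$ with $D(p)\le r$. By \eqref{dist}, $d_E(p)<\varrho$. A curve from $p$ to $E$ of length less than $d_E(p)+1$ cannot enter $N_{T-4}$, because $d_E\le2$ on $\Sigma\cap\partial N_T$. Such curves therefore stay in a compact subset of $\Sigma$. So $p$ is joined to $E$ by a minimizing geodesic.

Use geodesic polar coordinates about each point of $E$, following each geodesic only as long as it is defined and realizes $d_E$. Up to null sets, these coordinates are one-to-one and cover all such points $p$. Along a geodesic, the Jacobian $J>0$ satisfies $J(0)=0$ and $J'(0)=1$. It also satisfies $J''\le\frac12|A|^2J$, since the Gauss curvature is at least $-\frac12|A|^2$. For every $a\le\varrho$ in the interval considered, three integrations give
\[
\int_0^aJ\le\frac{\varrho^2}2+\frac14\int_0^a(\varrho-t)^2|A|^2J\,dt.
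\]
Integrate over the directions and sum over $E$. Since $\Area(\Sigma\cap N_T)\le C_Tn$, we obtain
\begin{equation}\label{pog}
V(r)\le C_Tnr^2+\frac14\int_\Sigma(\varrho-d_E)_+^2\,|A|^2.
\end{equation}

\emph{Step 3: stability.} Take $R=1.03r$ and $\psi(a)=(1-a/R)_+$. If $p\in\Sigma$ and $|x-p|<10\ell$, then $x\in\Gamma_0$, and $(\varrho-d_E(p))_+\le R\zeta(x)$ by \eqref{dist}. So \eqref{Abound} and \eqref{keyineq} give
\begin{equation}\label{lin}
\Big(\frac{99}{100}\Big)^2\sigma\int_\Sigma(\varrho-d_E)_+^2\,|A|^2\le R^2\cE(\psi).
\end{equation}

In $\cE_1$ we use $R|\zeta(x)-\zeta(y)|\le|x-y|$, and only points with $D(x)\le R+L$ matter. Those in $N_T$ contribute at most $C_Tn$ to $R^2\cE_1$. The others lie within $11L$ of $\Sigma$, where normal coordinates have Jacobian $1+o(1)$. At signed distance $a$ from $\Sigma$, (F) gives
\[
|\nabla u(x)|\int_{B_L(x)}K(x-y)|x-y|^2d\mu(y)\le g'(a)\int_{\R^3}K(\xi)|\xi|^2g'(a-\xi_3)\,d\xi+o(1).
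\]
Write $V_+=V(1.04r)$. By \eqref{sigma},
\[
R^2\cE_1\le\big((1+2s)\sigma+o(1)\big)V_++C_Tn.
\]
Next, $\omega(p,t)\le Ct/R$, and $\omega(p,t)=0$ unless $D(p)\le R+10^6t$. Since $t_*/R\to0$ as $R\to\infty$, \eqref{volumes} gives
\[
R^2(\cE_2+\cE_3)\le C\big(L^{-\gamma}+R^{2-\vartheta(1+2s)}\big)(V_++C_Tn).
\]
As $1+2s<3$, for large $L$, $k$ and $r$ we conclude that $R^2\cE(\psi)\le3\sigma V_++C_Tnr^2$. The lemma now follows from \eqref{pog} and \eqref{lin}, because $\frac34(\frac{100}{99})^2<\frac45$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $u$ is neither $\pm1$ nor a layer, and fix $L$ and $k$ as above. Fix $T$ so large that the term $CT^{-\gamma}n$ in $\cE(\psi)$ is at most $c_kn/2$. Then \eqref{keyineq} gives
\begin{equation}\label{final}
\tfrac12c_kn\le\cE_1+C(\cE_2+\cE_3).
\end{equation}

Let $R$ be large. Choose an integer $j$ with $0.9^jR\le1$, and take $\Lambda=60\cdot1.04^jR$. The cluster and $n$ depend on this choice, but the constants do not. For $r_T\le r\le3R$, apply Lemma \ref{area} $j$ times, and then the first bound in \eqref{volumes}. Since $\frac45\cdot1.04^3<0.9$, we get
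\[
V(r)\le C_Tnr^2\sum_{i<j}0.9^i+0.9^jC_Tnr^3\le C_Tnr^2.
\]
Using \eqref{volumes} again,
\begin{equation}\label{quad}
|\Gamma_0\cap\{D\le r\}|\le C_Tn(1+r)^2\ \text{ for }0\le r\le2R,\qquad\int_{\Gamma_0\cap\{D\le2R\}}\frac{dx}{(1+D)^2}\le C_Tn\log R.
\end{equation}

Now take
\[
\psi(a)=\Big(1-\frac{\log(1+a)}{\log(1+R)}\Big)_+.
\]
Only points with $D\le2R$ contribute to \eqref{final}. For the pairs in $\cE_1$,
\[
|\zeta(x)-\zeta(y)|\le\frac{C_T|x-y|}{(1+D(x))\log R},
\]
so $\cE_1\le C_Tn/\log R$. Next,
\[
\omega(p,t)\le\frac{Ct}{(1+D(p))\log R}\ \text{ if }1+D(p)\ge2\cdot10^6t,\qquad\omega(p,t)\le\frac{C_T\log t}{\log R}\ \text{ otherwise}.
\]
Since $\cT\subset\Gamma_0$, \eqref{quad} gives
\[
\cE_2\le\frac{C_Tn}{\log^2R}\int_L^\infty t^{\beta-2s}\big(\log R+\log^2t\big)\,dt\le\frac{C_Tn}{\log R},\qquad\cE_3\le C_TnR^{2-\vartheta(1+2s)}.
\]
Dividing \eqref{final} by $n$, we arrive at
\[
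c_k\le C_T\Big(\frac1{\log R}+R^{2-\vartheta(1+2s)}\Big),
\]
which is false for large $R$. Hence $u$ is $\pm1$ or a layer.

The BV bound in the theorem follows from $\int_\R g'=2$, and the energy bound then follows from \eqref{interp}.
\end{proof}

\section{Appendix: Proof of Corollary \ref{corC}}

The reduction to Theorem \ref{thmB} is known, see \cite[Remark 1.4]{GL}. It rests on two results for $f(u)=u-u^3$ and $1/2<s<1$.
\begin{itemize}
\item Let $u$ solve \eqref{AC} with $\partial_{x_d}u>0$. If each of its limits as $x_d\to\pm\infty$ is $\pm1$ or a layer, then $u$ minimizes the energy under compactly supported perturbations \cite[Appendix]{GL}.
\item Such minimizers are $1$-D when $d\le7$ \cite{Sav18}.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{corC}]
The function $\partial_{x_4}u$ is a positive solution of the linearized equation, so $u$ is stable. Its translates converge in $C^2_{\rm loc}$, as $x_4\to\pm\infty$, to stable solutions $u^\pm$ that do not depend on $x_4$. Test functions of the form $\varphi_1(x_1,x_2,x_3)\varphi_2(x_4/R)$, with $R\to\infty$, show that $u^\pm$ are stable solutions in $\R^3$. By Theorem \ref{thmB}, each of them is $\pm1$ or a layer. The two results above then show that $u$ is $1$-D.
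\end{proof}

\end{document}
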